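\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\an}{\mathrm{an}}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Small values of a section of an abelian scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\xi$ be a section generating an abelian scheme $A\to S$ of relative dimension $g$ over a number field. When $\dim S<g$, the relative Bogomolov conjecture predicts that the N\'eron--Tate height of $\xi(s)$ stays away from $0$ on a dense open subset of $S$.

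We prove this whenever the family becomes isotrivial at a single place. It is enough that, along one component of one special fiber of a model of $S$, the scheme $A$ be isogenous to a constant abelian variety and $\xi$ map this component to it generically finitely. Nothing is assumed about $g$, or about endomorphisms or monodromy in characteristic zero.

It follows that the conjecture holds for \emph{all} subvarieties of an abelian scheme over a complete base with supersingular reduction at one prime. Such schemes exist with full symplectic monodromy for every $g\geq 2$. We also treat the Pell families $y^2=x^{q+1}+x+t$. The general conjecture is not settled here.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction I: motivation.}

\subsection{}
Let $A\to S$ be an abelian scheme of relative dimension $g$ over a variety of dimension $d$. We say that a section $\xi$ \emph{generates} $A$ if $\Z\xi$ is Zariski-dense in the generic fiber. For such a section, the set of $s$ at which $\xi(s)$ is torsion changes its nature at the threshold $d=g$.

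For $d\geq g$, Andr\'e, Corvaja and Zannier \cite{ACZ} proved under natural hypotheses that this set is dense, by computing the rank of the Betti map of $\xi$. Gao \cite{G} then determined this rank in all cases. For $d<g$, Gao and Habegger \cite{GH} proved that the set is never Zariski-dense.

\subsection{}
Over $\bar\Q$, the torsion values are the zeros of $s\mapsto\hat h(\xi(s))$, where $\hat h$ is a fiberwise N\'eron--Tate height. We say that $\xi$ has \emph{dense small values} if
$$\{s\in S(\bar\Q):\ \hat h(\xi(s))<\varepsilon\}$$
is Zariski-dense in $S$ for every $\varepsilon>0$. The main question left below the threshold is the following.

\begin{conj}[relative Bogomolov conjecture]\label{RBC}
If $\xi$ generates $A$ and $d<g$, then $\xi$ does not have dense small values.
\end{conj}

For simple families over a curve this goes back to Zhang \cite{Z2}. The general form is due to Dimitrov, Gao and Habegger \cite{DGH}, who state it for subvarieties $X\subset A$. One passes from a subvariety to a section by pulling $A$ back to $X$ and taking the tautological section.

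\subsection{}
We recall the relevant literature.

(i) For a constant abelian scheme, the conjecture is the theorem of Ullmo \cite{U} and Zhang \cite{Z1}.
\smallskip

(ii) For products of elliptic schemes, it was proved by DeMarco and Mavraki \cite{DM} over a curve and by K\"uhne \cite{K2} in general. Their arguments compare equilibrium measures coming from the different factors. A simple family of Picard number one offers only one such measure.
\smallskip

(iii) Small points equidistribute in families, by work of K\"uhne \cite{K1} and of Yuan and Zhang \cite{YZ}. This gives statements of Bogomolov type for high fibered powers of a family of positive-dimensional subvarieties. Fibered powers of a section produce nothing new.
\smallskip

(iv) The theorems on torsion values, from those of Masser and Zannier (for instance \cite{MZ}) to \cite{GH}, count rational values of the Betti map. They have recently been extended to subgroup schemes \cite{BCGT} and to semiabelian schemes \cite{N}. A non-torsion point does not have rational Betti coordinates, however small its height, so it is invisible to the counting.

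\subsection{}
We prove Conjecture \ref{RBC} under a condition on the reduction of $(A,\xi)$ at one place. This falls short of the full conjecture, and Remark \ref{limit} explains where the method stops. The condition is compatible with arbitrary monodromy in characteristic zero, and so it reaches simple non-isotrivial families of every dimension.

\section{Introduction II: main results.}

\subsection{Isotrivial places}\label{places}
Let $S$ be a variety of dimension $d\geq1$ over a number field $K$, with function field $F$. A \emph{divisorial place} of $F$ is a discrete valuation $v$ whose residue field $\kappa$ has characteristic $p>0$ and transcendence degree $d$ over $\F_p$. Equivalently, $v$ is the order of vanishing along a component of a special fiber of a normal model of $S$. If $A_F$ has good reduction at $v$, we write $\bar A$ for the reduction and $\bar\xi\in\bar A(\kappa)$ for the reduction of $\xi$.

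An abelian variety over an algebraically closed field of characteristic $p$ is \emph{constant} if it comes from an abelian variety $B$ over $\bar\F_p$. The \emph{locus} of one of its points is the smallest subvariety of $B$, defined over $\bar\F_p$, which contains that point.

\begin{thm}\label{main}
Let $v$ be a divisorial place of good reduction, and let $\psi:\bar A\to B$ be a homomorphism, over $\bar\kappa$, to a constant abelian variety. Assume that the locus $Z$ of $\psi(\bar\xi)$ has dimension $d$, and that one of the following holds:
\begin{enumerate}
\item[(a)] $\xi$ generates $A$, $\psi$ is surjective, and $d<\dim B$;
\item[(b)] $Z$ is not a translate of an abelian subvariety.
\end{enumerate}
Then $\xi$ does not have dense small values.
\end{thm}

When $\psi$ is an isogeny, (a) is exactly the hypothesis of Conjecture \ref{RBC}. The simplest way for a family to become constant is that a component gets contracted to a point of the base.

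\begin{cor}\label{vertical}
Let $\sA\to\sS$ be an abelian scheme, with $\sS$ of finite type over $\sO_K$, and let $X$ be a subvariety of $\sA_K$. Suppose that some geometric component of some special fiber of the closure of $X$ lies in a single fiber of $\sA\to\sS$, and is not a translate of an abelian subvariety. Then $\hat h$ is bounded below by a positive constant on a dense open subset of $X$.
\end{cor}

For $\sS={\rm Spec}\,\sO_K[1/N]$ the hypothesis holds at almost every prime, unless $X$ is itself a translate of an abelian subvariety. So the corollary contains the theorem of Ullmo and Zhang. It shows that their conclusion survives $p$-adic deformations in which the abelian variety is allowed to move with the point.

\subsection{Reduction of a section with dense small values}
In \ref{nd} we define what it means for $\xi$ to be \emph{non-degenerate at $v$}. This is an analogue in characteristic $p$ of the Betti map having rank $2d$. For $d=1$ it says that $\bar\xi$ has positive N\'eron--Tate height over $\kappa$.

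\begin{thm}\label{transfer}
Assume that $\xi$ has dense small values and is non-degenerate at $v$. If a subset of $(\Z\xi)^r$ is Zariski-dense in $A_F^r$, then its reduction is Zariski-dense in $\bar A^r$.
\end{thm}

\begin{thm}\label{trace}
Under the same assumptions, suppose that $\xi$ generates $A$. Then $\bar\xi$ generates $\bar A$. Moreover, for every surjection $\psi$ of $\bar A_{\bar\kappa}$ onto a constant abelian variety $B$, the locus of $\psi(\bar\xi)$ is $B$. In particular $\dim B\leq d$.
\end{thm}

Theorem \ref{transfer} comes from $p$-adic equidistribution on the total space of $A^r$. To derive Theorem \ref{trace}, note that the Frobenius endomorphism $\pi$ of $B$ preserves $Z$, so that all the points $\pi^j\psi(\bar\xi)$ lie in $Z$. In general $\pi$ does not lift to $A$. But the coordinates $a_j\in\Z^r$ of $\pi^j$ in a basis of $\Z[\pi]$ are integers, and the sections $a_j\xi$ of $A^r$ make sense in characteristic zero. They are Zariski-dense there, whereas modulo $v$ they are confined to the preimage of $Z$.

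Several of these ideas have precedents. Replacing Frobenius by an integer matrix acting on a power of $A$ is a device from Hrushovski's proof of the Manin--Mumford conjecture \cite{H2}, see also \cite{PR}. Frobenius orbits are the exceptions to the Mordell--Lang statement in characteristic $p$ studied by Moosa and Scanlon \cite{MS}. Bombieri and Zannier \cite{BZ} used lifts of Frobenius to treat small points on CM abelian varieties. Xie and Yang \cite{XY} recently used non-archimedean equidistribution, on a single abelian variety, to deduce Faltings' isogeny theorem from Tate's. Theorem \ref{transfer} is in the same spirit.

\subsection{Applications}
If the whole special fiber is isotrivial up to isogeny, no condition on the section remains.

\begin{thm}\label{all}
Let $w$ be a place of $K$ above $p$, let $\sS$ be a proper scheme over the local ring $\sO_{K,w}$, and let $\sA\to\sS$ be an abelian scheme. Assume that every geometric fiber of $\sA\to\sS$ in characteristic $p$ is isogenous to a constant abelian variety. Then the relative Bogomolov conjecture holds for every subvariety of $\sA_{\bar\Q}$, and for every section of every pull-back of $\sA_{\bar\Q}$.
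\end{thm}

By \cite[Th. 4.2]{O1}, the assumption holds when the fibers in characteristic $p$ are supersingular. This imposes no restriction on the monodromy.

\begin{prop}\label{examples}
Let $g\geq2$ and $1\leq e\leq g/2$, and let $n\geq3$ be prime to $p$. There is a smooth projective subvariety of dimension $e$ in the moduli space $\sA_{g,n}$, defined over a number field, over which the universal abelian scheme satisfies the assumption of Theorem \ref{all} and has Zariski-dense monodromy in $Sp_{2g}$.
\end{prop}

\subsection{}
Our last result concerns the \emph{hyperelliptic case}. Let $q\geq5$ be an odd prime power. The curve
\begin{equation}\label{curve}
y^2=x^{q+1}+x+t
\end{equation}
has genus $(q-1)/2$ and two points $\infty^\pm$ at infinity. Let $\xi(t)$ be the class of $\infty^+-\infty^-$ in its jacobian.

\begin{thm}\label{pell}
There is an $\varepsilon>0$ such that $\hat h(\xi(t))\geq\varepsilon$ for all but finitely many $t\in\bar\Q$.
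\end{thm}

The point $\xi(t)$ is torsion precisely when the polynomial Pell equation for $x^{q+1}+x+t$ is solvable. For $q=5$, the finiteness of the set of such $t$ is a theorem of Masser and Zannier \cite{MZ}.

\section{Non-degeneracy at a place.}

\subsection{Setting and notation}\label{setting}
Varieties over number fields are quasi-projective and geometrically irreducible. The height $\hat h$ is attached to a symmetric, rigidified, relatively ample line bundle $L$.

Two such heights bound each other up to a constant factor over a dense open subset of $S$. Likewise a homomorphism multiplies heights by a bounded factor at most. Hence having dense small values does not depend on $L$, passes to images under homomorphisms, and is unaffected by a dominant generically finite base change. We shall therefore shrink $S$ freely, and in particular take it smooth.

We may also replace $F$ by a finite extension, $K$ by its algebraic closure in the new field, and $v$ by one of its extensions, which is again divisorial. By lifting minimal polynomials, we can arrange in this way that the new residue field contains any given finite extension of $\kappa$.

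We write $\sO_v$ for the valuation ring of $v$, and $w$ for the place of $K$ below $v$.

\subsection{Degrees}\label{nd}
Let $\kappa$ be a finitely generated field of transcendence degree $d$ over $\F_p$. A point $P\in\P^N(\kappa)$ extends to a morphism $f:V\to\P^N$ on some normal projective model $V$ of $\kappa$. We set
$$\deg P=(f^*\sO(1))^d,$$
the intersection number being taken over $\F_p$. It does not depend on $V$. In a finite extension $\kappa'$ it is multiplied by $[\kappa':\kappa]$.

If $P'$ is obtained from $P$ by deleting coordinates, the remaining ones being not all zero, then
\begin{equation}\label{mono}
\deg P'\leq\deg P.
\end{equation}
Indeed, on a common model the corresponding divisors $D'$ and $D$ are nef and $D-D'$ is effective, so that $D^d-D'^d=(D-D')\cdot\sum_i D^iD'^{\,d-1-i}\geq0$.

\begin{defn}
The section $\xi$ is \emph{non-degenerate at $v$} if $A_F$ has good reduction at $v$ and there is a $\kappa$-morphism $\sigma:\bar A\to\P^m$ such that
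\begin{equation}\label{defnd}
\limsup_{k\to\infty}\ 4^{-kd}\deg\sigma(2^k\bar\xi)>0.
\end{equation}
\end{defn}

This property is preserved by finite extensions of $F$.

\begin{lemma}\label{crit}
Suppose that $A_F$ has good reduction at $v$. Then $\xi$ is non-degenerate at $v$ in each of the following cases.
\begin{enumerate}
\item There are an abelian variety $B$ over a finite subfield of $\kappa$ and a homomorphism $\psi:\bar A\to B_\kappa$ such that the locus of $\psi(\bar\xi)$ has dimension $d$.
\item The pair $(\bar A,\bar\xi)$ extends to an abelian scheme with a section over a projective model $V$ of $\kappa$, and $(\bar\xi^*\sL)^d>0$ for some symmetric, rigidified, relatively ample $\sL$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (1), compose $\psi$ with the embedding of $B$ by a symmetric very ample bundle. For the resulting $\sigma$ we have $\deg\sigma(2^k\bar\xi)=4^{kd}\deg\sigma(\bar\xi)$. The last degree is positive because $\psi(\bar\xi)$ defines a generically finite map.

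In case (2), choose $c\geq1$ and a line bundle $H$ on $V$ such that $c\sL+H$ is very ample on the total space, and let $\sigma$ be the associated embedding. Then $\deg\sigma(2^k\bar\xi)=(4^kc\,\bar\xi^*\sL+H)^d$, a polynomial of degree $d$ in $4^k$ with positive leading coefficient.
\end{proof}

\subsection{Lifting to characteristic zero}
The morphism $\sigma$ need not lift, but it is dominated by one that does.

\begin{lemma}\label{lift}
Let $\sA_v$ be the abelian scheme over $\sO_v$ extending $A_F$, and let $\sigma:\bar A\to\P^m$ be a $\kappa$-morphism. There is a closed embedding $\tau:\sA_v\to\P^N_{\sO_v}$, with $\tau^*\sO(1)$ symmetric, whose reduction satisfies
$$\deg\bar\tau(y)\geq\deg\sigma(y)\quad\text{for all }y\in\bar A(\kappa).$$
\end{lemma}

\begin{proof}
Write $\sigma=(b_0:\ldots:b_m)$. Let $\sL$ be a high power of a symmetric ample bundle on $\sA_v$. Then $\sL$ is very ample, every section of its reduction $\bar\sL$ lifts, and $\bar\sL\otimes\sigma^*\sO(-1)$ is generated by finitely many global sections $e_l$. Define $\tau$ by a basis of $H^0(\sA_v,\sL)$ together with lifts of all the products $b_ie_l$.

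Given $y$, choose $l$ with $e_l(y)\neq0$. The coordinates $(b_ie_l)(y)$, $0\leq i\leq m$, of $\bar\tau(y)$ represent $\sigma(y)$, and \eqref{mono} applies.
\end{proof}

\section{From characteristic zero to characteristic $p$.}

This section proves Theorem \ref{transfer}. We show that the canonical measure on the total space of $A^r$ has an atom at the generic point of $\bar A^r$. Sections whose reductions stay in a proper subvariety cannot account for this atom.

\subsection{Equidistribution}\label{equi}
Let $E\to S$ be an abelian scheme with a symmetric, rigidified, relatively ample bundle $M$. Let $Y\subset E$ be a closed subvariety of dimension $n$, and $Y^\an$ its Berkovich space over $K_w$. Yuan and Zhang extend $M$ to a nef adelic line bundle $\overline M$ by Tate's limit process. They attach to it a degree $\deg_M Y\geq0$ and a Radon measure $c_1(\overline M|_Y)^n$ on $Y^\an$. Convergence of measures will always be tested against compactly supported continuous functions. We use two facts.

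\smallskip
(E1) \cite[\S\S 3.6, 6.1]{YZ}. Suppose that $M=\rho^*\sO(1)$ for a morphism $\rho:E\to\P^{N'}_K$. Let $\nu_k$ be the Chambert-Loir measure on $Y^\an$ of the pull-back of $\sO(1)$, with its standard metric, under $\rho\circ[2^k]$. Then $4^{-kn}\nu_k$ converges to $c_1(\overline M|_Y)^n$, and its total mass converges to $\deg_MY$.

\smallskip
(E2) \cite[Th. 6.2.3]{YZ}. Suppose that $\deg_MY>0$, and put $\mu_Y=c_1(\overline M|_Y)^n/\deg_MY$. Let $(y_i)$ be a sequence in $Y(\bar K)$ with $\hat h_M(y_i)\to0$, which is \emph{generic}: each proper closed subset of $Y$ contains only finitely many of its terms. Then the uniform probability measures on the Galois orbits of the $y_i$ converge to $\mu_Y$.

\smallskip
The measure $\nu_k$ is explicit \cite{CL}. Take a normal projective model of $Y$ on which $\rho\circ[2^k]$ extends to a morphism to $\P^{N'}_{\sO_K}$. Each component $W$ of the fiber at $w$ defines a point of $Y^\an$, and $\nu_k$ is supported on these points. The mass at such a point is the multiplicity of $W$ times the degree of the pull-back of $\sO(1)$ to $W$, taken over the residue field $\F_w$.

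\subsection{An atom}\label{atomsec}
Assume that $\xi$ is non-degenerate at $v$. Choose $\sigma$ as in \eqref{defnd} and $\tau$ as in Lemma \ref{lift}. After shrinking $S$, the map $\tau$ is an embedding of $A$ over $S$ and $L=\tau^*\sO(1)$ is rigidified.

For $r\geq0$ let $G=A^r$ be the fibered power, so that $G=S$ when $r=0$. We embed $G$ in $E=A^{r+1}$ by
$$(y_1,\ldots,y_r)\mapsto(\xi(s),y_1,\ldots,y_r),\qquad y_i\in A_s.$$
Let $\rho$ be the composite of $\tau^{r+1}$ with the Segre embedding, and $M=\rho^*\sO(1)$. The height on $G$ is then
\begin{equation}\label{height}
\hat h_M(y)=\hat h(\xi(s))+\hat h(y_1)+\cdots+\hat h(y_r).
\end{equation}
The order of vanishing along the special fiber $\bar A^r$ of $\sA_v^r$ is a divisorial place $\tilde v$ of $K(G)$. We regard it as a point of $G^\an$ above $v\in S^\an$.

\begin{lemma}\label{atom}
One has $\deg_MG>0$ and $\mu_G(\{\tilde v\})>0$.
\end{lemma}

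\begin{proof}
Here $n=d+rg$. The reduction of $\rho\circ[2^k]$ at $\tilde v$ is a point $P_k$ of projective space over the function field of $\bar A^r$. To compute its degree, choose projective models $W$ of this field and $V$ of $\kappa$, with a morphism $W\to V$, on which all the maps involved are morphisms.

The divisor of $P_k$ is $D_0+D_1$. Here $D_0$ is pulled back from $V$ and corresponds to $\bar\tau(2^k\bar\xi)$, and $D_1$ corresponds to the other $r$ factors. Both are nef, and $D_1$ has degree at least $4^{krg}$ on the generic fiber of $W\to V$. Therefore
$$\deg P_k\ \geq\ D_0^d\cdot D_1^{rg}\ \geq\ 4^{krg}\deg\bar\tau(2^k\bar\xi)\ \geq\ 4^{krg}\deg\sigma(2^k\bar\xi).$$
Computing $\nu_k$ on a model where $\tilde v$ is a component of the special fiber, we obtain
$$4^{-kn}\nu_k(\{\tilde v\})\ \geq\ [\F_w:\F_p]^{-1}\,4^{-kd}\deg\sigma(2^k\bar\xi).$$
By \eqref{defnd}, the right side is at least some $c>0$ for infinitely many $k$. By (E1), $\deg_MG\geq c$, and $\int\varphi\,c_1(\overline M|_G)^n\geq c\,\varphi(\tilde v)$ for every test function $\varphi\geq0$. The lemma follows.
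\end{proof}

In particular, taking $r=0$, we may apply (E2) to $S$ itself.

\subsection{Proof of Theorem \ref{transfer}}
Let $\Sigma\subset(\Z\xi)^r$ be Zariski-dense in $A^r_F$, and suppose that its reduction is not Zariski-dense in $\bar A^r$. We regard the elements of $\Sigma$ as sections $\eta:S\to G$.

Embed $\sA_v^r$ in a projective space over $\sO_v$, with coordinates $T_i$. There is a homogeneous polynomial $f$ over $\sO_v$ whose reduction vanishes at all the points $\bar\eta$, $\eta\in\Sigma$, but not on all of $\bar A^r$. Shrink $S$ so that the embedding and the coefficients of $f$ are defined over $S$. Then
$$u=|f(T)|\,/\max_i|T_i|^{\deg f}$$
is a continuous function on $G^\an$. If $\varpi$ is a uniformizer of $v$, we have
\begin{equation}\label{gap}
u(\tilde v)=1,\qquad u(\eta(v))\leq|\varpi|_v<1\quad\text{for all }\eta\in\Sigma.
\end{equation}

Put $\delta=\mu_G(\{\tilde v\})$, which is positive by Lemma \ref{atom}. Choose a continuous $\chi:\R\to[0,1]$ with $\chi(1)=1$ which vanishes on $[0,|\varpi|_v]$. Since $\mu_S$ is a Radon measure, there is a compactly supported continuous $b:S^\an\to[0,1]$ with
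$$b(v)=1,\qquad\int b\,d\mu_S<\mu_S(\{v\})+\delta/2.$$
Let $\varphi$ be the product of $\chi\circ u$ and the pull-back of $b$ to $G^\an$. It has compact support, because $G\to S$ is proper. We have $\varphi(\tilde v)=1$. For $\eta\in\Sigma$, the function $\varphi\circ\eta$ is at most $b$, and it vanishes at $v$ by \eqref{gap}. Hence
\begin{equation}\label{sep}
\int\varphi\,d\mu_G\geq\delta,\qquad\int\varphi\circ\eta\;d\mu_S<\delta/2\quad\text{for all }\eta\in\Sigma.
\end{equation}

A variety over $K$ has countably many closed subsets. As $\xi$ has dense small values, there is therefore a generic sequence $(s_m)$ in $S(\bar K)$ with $\hat h(\xi(s_m))\to0$. By (E2) its Galois orbits converge to $\mu_S$. Let also $C_1\subset C_2\subset\cdots$ be proper closed subsets of $G$ such that every proper closed subset lies in one of them.

Fix $i$. Since $\Sigma$ is dense, it contains a section $\eta=(a_1\xi,\ldots,a_r\xi)$ whose image does not lie in $C_i$. For $m$ large enough, the point $y_i=\eta(s_m)$ has three properties.
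\begin{enumerate}
\item It lies outside $C_i$, because $(s_m)$ is generic.
\item By \eqref{height}, $\hat h_M(y_i)=(1+\sum a_l^2)\,\hat h(\xi(s_m))<1/i$.
\item The mean of $\varphi$ on its Galois orbit is less than $\delta/2$. Indeed $\eta$ is defined over $K$, so this is the mean of $\varphi\circ\eta$ on the orbit of $s_m$, and \eqref{sep} applies.
\end{enumerate}
By (1), (2) and (E2), the means in (3) converge to $\int\varphi\,d\mu_G\geq\delta$ as $i\to\infty$. This is a contradiction. \qed

\section{Frobenius orbits.}

\subsection{Density in characteristic zero}
Let $B\neq0$ be an abelian variety over a finite field. Let $\pi$ be a positive power of its Frobenius endomorphism, chosen so that the roots of its characteristic polynomial generate a torsion-free subgroup of $\bar\Q^\times$. Fix a $\Z$-basis $\alpha_1,\ldots,\alpha_r$ of the ring $\Lambda=\Z[\pi]\subset{\rm End}\,B$. For $\alpha=\sum a_l\alpha_l\in\Lambda$, put
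$$\alpha\otimes\xi=(a_1\xi,\ldots,a_r\xi)\in A^r(F).$$

\begin{lemma}\label{dense}
If $\xi$ generates $A$, the points $\pi^j\otimes\xi$, $j\geq0$, are Zariski-dense in $A^r_F$.
\end{lemma}

\begin{proof}
Suppose not. These points lie in the finitely generated group $(\Z\xi)^r$, and $F$ has characteristic zero. By Faltings' theorem \cite{F}, they lie in finitely many translates of proper abelian subvarieties of $A^r_{\bar F}$. So there is a proper abelian subvariety $H$, one translate of which contains $\pi^j\otimes\xi$ for infinitely many $j$.

The subgroup $\{\alpha\in\Lambda:\alpha\otimes\xi\in H\}$ has rank less than $r$, because $(N\Z\xi)^r$ is dense for every $N\geq1$. Let $\lambda:\Lambda\to\Z$ be a non-zero linear form which vanishes on it. Then $\lambda(\pi^j)$ takes some value $c$ infinitely often.

The sequence $\lambda(\pi^j)-c$ is a linear recurrence whose characteristic roots are among $1$ and those of $\pi$. No quotient of two distinct roots is a root of unity. By the Skolem--Mahler--Lech theorem, such a sequence vanishes identically as soon as it has infinitely many zeros. Hence $\lambda$ vanishes on $(\pi-1)\Lambda$. But $\pi-1$ is an isogeny, so this subgroup has finite index in $\Lambda$. Thus $\lambda=0$, a contradiction.
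\end{proof}

\subsection{Proof of Theorem \ref{trace}}
The first assertion is Theorem \ref{transfer} for the set $\Z\xi$, with $r=1$.

For the second we may assume $B\neq0$. By \ref{setting}, we may also assume that $B$ and the locus $Z$ of $\psi(\bar\xi)$ are defined over a finite subfield of $\kappa$, and that $\psi$ is defined over $\kappa$. Take $\pi$ and $\alpha_1,\ldots,\alpha_r$ as above, relative to that finite field. Then $\pi(Z)=Z$. The homomorphism
$$\Psi:\bar A^r\to B_\kappa,\qquad(y_1,\ldots,y_r)\mapsto\sum_l\alpha_l(\psi(y_l))$$
is surjective, since $1\in\Lambda$. It satisfies $\Psi(\alpha\otimes\bar\xi)=\alpha(\psi(\bar\xi))$ for all $\alpha\in\Lambda$. In particular
$$\Psi(\pi^j\otimes\bar\xi)=\pi^j(\psi(\bar\xi))\in Z(\kappa)\qquad\text{for all }j\geq0.$$
By Lemma \ref{dense} and Theorem \ref{transfer}, the points $\pi^j\otimes\bar\xi$ are dense in $\bar A^r$. Hence $\Psi^{-1}(Z_\kappa)=\bar A^r$, and $Z=B$. \qed

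\subsection{Proof of Theorem \ref{main} and Corollary \ref{vertical}}
Suppose that $\xi$ has dense small values. After a finite extension, Lemma \ref{crit}(1) shows that $\xi$ is non-degenerate at $v$. In case (a), Theorem \ref{trace} gives $\dim B\leq d$, a contradiction.

In case (b), let $A'$ be the identity component of the Zariski closure of $\Z\xi$ in $A_F$, and choose $N\geq1$ with $N\xi\in A'(F)$. Then $N\xi$ generates $A'$ and has dense small values. Being an abelian subvariety of $A_F$, the variety $A'$ has good reduction at $v$, and its inclusion reduces to a homomorphism $\bar A'\to\bar A$. Let $B'\subset B$ be the image of the composite with $\psi$. It is constant, by Chow's rigidity theorem for abelian subvarieties.

The image of $N\bar\xi$ in $B'$ has locus $NZ$, which has dimension $d$. Case (a), applied to $(A',N\xi)$, forces $\dim B'=d$, so $NZ=B'$. Then $Z$ is an irreducible component of $[N]^{-1}B'$, hence a translate of $B'$. This contradicts (b), and the theorem is proved.

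For the corollary, enlarge $K$ so that the given component $V$ is geometrically irreducible. The closure of $X$ is flat over $\sO_K$, so $\dim V=\dim X$. A component above $V$ in the normalization of this closure defines a divisorial place of $K(X)$. At this place the reduction of the abelian scheme is constant, and the reduction of the tautological section has locus $V$. So case (b) applies. \qed

\begin{rem}\label{limit}
Suppose that $\bar\xi$ generates $\bar A$ and that $\bar A_{\bar\kappa}$ has no constant isogeny factor. Then the conclusion of Theorem \ref{transfer} holds whether or not small values are dense. Indeed, by Hrushovski's theorem \cite{H1}, a non-dense subset of $(\Z\bar\xi)^r$ then lies in finitely many cosets of subgroups of rank less than $r$, and such a set is not dense in characteristic zero either. Our method therefore says nothing about a section for which all non-degenerate places are of this kind.
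\end{rem}

\section{Abelian schemes with an isotrivial special fiber.}

\subsection{}
We prove Theorem \ref{all} in a form suited to induction. Let $T$ be a variety of dimension $d$ over $\bar\Q$ and $\xi:T\to\sA_{\bar\Q}$ a morphism. We view $\xi$ as a section of the pull-back $A\to T$ of $\sA$. Let $A_\xi$ be the Zariski closure of $\Z\xi$ in the generic fiber. We claim:

\smallskip
$(*)$\quad \emph{if $\xi$ has dense small values, then $\dim A_\xi\leq d$.}
\smallskip

For $d=0$ this says that a point of height zero is torsion. Let $d\geq1$, and assume $(*)$ in smaller dimension. Replacing $\xi$ by a multiple, we may suppose that $A_\xi$ is connected. After shrinking $T$ it is an abelian subscheme of $A$, generated by $\xi$. We distinguish two cases according to the generic rank of the Betti map $\beta$ of $\xi$ (see \cite[\S3]{ACZ}).

\subsection{The case ${\rm rk}\,\beta=2d$}
Enlarge $K$, and extend $w$, so that everything is defined over $K$. Since $\sA$ is proper over $\sO_{K,w}$, the map $\xi$ extends to a morphism $\sT\to\sA$ on some normal, flat, projective model $\sT$ of $T$. The pull-back of $\sA$ to the normal scheme $\sT$ is projective. So it carries a symmetric, rigidified, relatively ample bundle $\sL$.

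Over $\C$, the class of $\sL$ is represented by the Betti form, which is semipositive and whose kernel is tangent to the fibers of the Betti map (see \cite[\S6.2]{YZ}). The condition ${\rm rk}\,\beta=2d$ thus gives $(\xi^*\sL)^d>0$ on the generic fiber of $\sT$. By flatness, this number is the sum, with multiplicities, of the degrees of $\xi^*\sL$ on the components of the special fiber. One component therefore has positive degree. Let $v$ be the divisorial place it defines. By Lemma \ref{crit}(2), $\xi$ is non-degenerate at $v$.

The variety $A_\xi$ has good reduction at $v$, and the induced homomorphism $\bar A_\xi\to\bar A$ has finite kernel, by Poincar\'e reducibility. Composing $\sigma$ with this homomorphism, we see that $\xi$ is also non-degenerate at $v$ as a section of $A_\xi$. By assumption $\bar A$ is isogenous over $\bar\kappa$ to a constant abelian variety. Hence so is $\bar A_\xi$, and Theorem \ref{trace} gives $\dim A_\xi\leq d$.

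\subsection{The case ${\rm rk}\,\beta<2d$}
We apply Gao's criterion \cite[Th. 1.1]{G}. After a finite covering of $T$, it provides an abelian subscheme $H\subset A_\xi$, of relative dimension $h$, with the following property. Let $\xi'$ be the image of $\xi$ in $A'=A_\xi/H$, and let $\iota$ be the map from $T$ to a universal abelian variety which classifies $(A',\xi')$. Then the closure $T'$ of $\iota(T)$ has dimension
\begin{equation}\label{gao}
d'<d-h.
\end{equation}
By rigidity of abelian subschemes, all of this is defined over $\bar\Q$.

The section $\xi'$ generates $A'$ and has dense small values. It is the pull-back of the tautological section over $T'$, which therefore has the same two properties. After shrinking $T$, choose a homomorphism $e:A'\to A$ with finite kernel, and a subvariety $T''\subset T$ of dimension $d'$ which dominates $T'$. As $T''\to T'$ is generically finite, the restriction of $\xi'$ to $T''$ again generates $A'$ and has dense small values.

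The induction hypothesis applies to $e(\xi')|_{T''}$, viewed as a morphism to $\sA_{\bar\Q}$. It gives $\dim A_\xi-h\leq d'$. Together with \eqref{gao} this proves $(*)$, and with it Theorem \ref{all}. \qed

\section{The hyperelliptic case.}

\subsection{}
We prove Theorem \ref{pell}. Let $p$ be the prime dividing $q$, and let $v$ be the Gauss valuation of $\Q(t)$ above $p$, so that $\kappa=\F_p(t)$. Put $D=x^{q+1}+x+t$. Modulo $p$ we have $D'=(x+1)^q$ and $D(-1)=t$. So $D$ remains separable, and the curve \eqref{curve} and its jacobian have good reduction at $v$.

Let $a\in\bar\kappa$ be a root of $D$. It is transcendental over $\F_p$, since $t=-a^{q+1}-a$. The substitution $x=a+1/u$, $y=Yu^{-(q+1)/2}$ turns the reduced curve into
$$Y^2=(a+1)^qu^q+au+1,$$
and $\infty^\pm$ become the points $(u,Y)=(0,\pm1)$. Choose $c,e,b\in\bar\kappa$ with
$$c^{q-1}=-a/(a+1)^q,\qquad e=-ac,\qquad b^q-b=1/e.$$
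Then $(a+1)^qc^q=e$. The further substitution $u=c(U-b)$, $Y=e^{1/2}W$ gives the constant curve
$$C_0:\quad W^2=U^q-U,$$
on which $\infty^\pm$ become the points $P^\pm=(b,\pm e^{-1/2})$.

\subsection{}
Since $e^{q-1}=-(a/(a+1))^q$ is transcendental, $P^+$ is a generic point of $C_0$. Let $O$ be the point at infinity of $C_0$. In the constant abelian variety $B={\rm Jac}\,C_0$, the point $\bar\xi$ becomes $[P^+-P^-]=2[P^+-O]$. Its locus $Z$ is the image of the Abel--Jacobi curve under multiplication by $2$.

Thus $Z$ is a curve through the origin which generates $B$. As $\dim B=(q-1)/2\geq2$, it is not a translate of an abelian subvariety. Theorem \ref{main}(b) applies, and a non-dense subset of the $t$-line is finite. \qed

\begin{rem}
Let $D_0\in\Z[x]$ have degree $2g+2\geq6$, and suppose that it remains separable of that degree modulo an odd prime $p$. Let $R\in\Z[x,t]$ be \emph{any} polynomial of degree at most $2g+2$ in $x$. The conclusion of Theorem \ref{pell} holds for the family
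$$y^2=x^{2g+2}D_0(t+1/x)+p\,R(x,t).$$
Indeed, its reduction is the constant curve $W^2=D_0(U)$, with $\infty^\pm$ at $U=t$, and the same argument applies.
\end{rem}

\section{Appendix: supersingular reduction with full monodromy.}

We prove Proposition \ref{examples}. Let $\sA^*$ be the minimal compactification of $\sA_{g,n}$ over $\Z_{(p)}$. It is projective of relative dimension $m=g(g+1)/2$, and the Hodge line bundle $\omega$ is ample on it \cite{FC}.

\subsection{The special fiber}
Let $X_i$ be the union of the closures of the Ekedahl--Oort strata of codimension $i$ in the special fiber of $\sA^*$. On each $X_i$ there is a section of a positive power of $\omega$ whose zero set is $X_{i+1}$. These are the glued Hasse invariants of Boxer \cite[\S\S1.5--1.6]{B}; see also \cite{GK}.

The strata are indexed by sequences $\phi(0)=0,\phi(1),\ldots,\phi(g)$ with steps $0$ or $1$, and the stratum of $\phi$ has dimension $\sum\phi(i)$ \cite{O2}. It lies in the supersingular locus if $\phi(\lceil g/2\rceil)=0$ \cite[4.8]{CO}. Any other stratum has dimension at least $\lfloor g/2\rfloor+1$. Since $e\leq g/2$, the set $X_{m-e}$ lies in the supersingular locus, which is complete and does not meet the boundary.

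\subsection{Lifting the equations}
As $\omega$ is ample, for $N$ large and sufficiently divisible, suitable powers of the first $m-e$ Hasse invariants extend to sections $f_0,\ldots,f_{m-e-1}$ of the very ample bundle $\omega^N$ on $\sA^*$. For arbitrary $h_i\in H^0(\sA^*,\omega^N)$, let $\sS$ be the common zero scheme of the sections $f_i+ph_i$. It is proper over $\Z_{(p)}$, and its special fiber is supported on $X_{m-e}$. Hence $\sS$ avoids the boundary, and the universal abelian scheme over it has supersingular fibers in characteristic $p$.

The tuples $(f_i+ph_i)$ are Zariski-dense among all tuples of sections of $\omega^N$ over $\Q$. For a general choice, Bertini's theorem shows that $\sS_\Q$ is smooth of dimension $e$. By the Lefschetz theorem for quasi-projective varieties \cite[Part II, 1.2]{GM}, it meets each connected component of $\sA_{g,n}(\C)$ in a connected variety, whose fundamental group maps onto that of the component. The monodromy group is then the principal congruence subgroup of level $n$, which is Zariski-dense in $Sp_{2g}$. Any geometric component of $\sS_\Q$ therefore has the required properties. \qed

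\end{document}
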